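# Rigid surfaces with any projective fundamental group, and Murphy's law without smooth factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth projective surface over $\overline{\mathbb Q}$ is dominated by an infinitesimally rigid surface with ample canonical bundle and the same fundamental group. In particular, simply connected rigid surfaces of general type exist. More generally, the Kuranishi space of the dominating surface can be prescribed exactly. This determines which germs are Kuranishi spaces of canonically polarized surfaces.

## 1. Introduction

Surfaces are smooth, connected and projective over $\mathbb C$. We write $\operatorname{Def}(X)$ for the Kuranishi space of $X$ and for its deformation functor. A surface is *rigid* if $\operatorname{Def}(X)$ has dimension zero, and *infinitesimally rigid* if $H^1(X,T_X)=0$.

### Previous results

Bauer and Catanese [BC] reduced the classification of rigid surfaces to those of general type. All examples known to them were aspherical. They asked whether some infinitesimally rigid surface of general type is not aspherical (Question 1.5 A), and whether some rigid one is not infinitesimally rigid (Question 1.5 B).

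- Frapporti and Gleissner [FG] answered the analogue of A in dimensions at least 3, leaving surfaces open. Further rigid surfaces, and a catalogue, are in [SU]. I know of no earlier simply connected rigid surface of general type.
- Bauer and Pignatelli [BP] answered B. Böhning, von Bothmer and Pignatelli [BBP] then realized $\operatorname{Spec}\mathbb C[x]/(x^2)$ as the Kuranishi space of a surface with ample canonical bundle.
- Vakil [V] realized every singularity of finite type over $\mathbb Z$ on a moduli space of surfaces, *up to a smooth factor*, and asked whether that factor can be removed. Because of this factor, his theorem does not yield rigid surfaces.
- Paranjape [Pa] expressed every surface over $\overline{\mathbb Q}$ as a cover of the plane branched inside a rigid divisor. There the rigidity concerns the divisor, not the surface.

### New results

**Main Theorem.** *Let $Y$ be a surface defined over $\overline{\mathbb Q}$. Let $Z$ be a scheme of finite type over $\overline{\mathbb Q}$ and let $z\in Z(\overline{\mathbb Q})$. There are a surface $X$ defined over $\overline{\mathbb Q}$ and a surjective morphism $X\to Y$ such that:*

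1. *$K_X$ is ample;*
2. *$\pi_1(X)\to\pi_1(Y)$ is an isomorphism;*
3. *$\operatorname{Def}(X)\cong (Z,z)$ as germs of complex spaces.*

*The surface $X$ is a $(\mathbb Z/3)^r$-cover of a blow-up of $Y$, and $K_X^2$ can be made arbitrarily large.*

A *projective group* is the fundamental group of a smooth complex projective variety.

**Corollary A.** *Every projective group, including the trivial group, is the fundamental group of infinitely many infinitesimally rigid surfaces with ample canonical bundle.*

This answers Question A: rigidity imposes no restriction on the fundamental group.

**Corollary B (a Belyi theorem for surfaces).** *A surface is birational to one defined over $\overline{\mathbb Q}$ if and only if it is birational to $X/G$, with $X$ an infinitesimally rigid surface, $K_X$ ample and $G\subset\operatorname{Aut}X$.*

**Corollary C.** *Fix a projective group $\Gamma$. A germ is the Kuranishi space of a surface with ample canonical bundle and fundamental group $\Gamma$ if and only if it is the germ of a finite type $\overline{\mathbb Q}$-scheme at a complex point.*

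This answers Vakil's question for deformation spaces of surfaces in characteristic zero. In particular, every fat point over $\overline{\mathbb Q}$ occurs.

**Corollary D.** *For every $\tau\ne1$ in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ there is a simply connected rigid surface $X$ of general type such that $X^\tau$ is homeomorphic, but not deformation equivalent, to $X$.*

The Galois action was known to be faithful on irreducible components of moduli [EV], and on connected components by means of surfaces with infinite fundamental group [BCG].

### Method

As in [V] and [BBP], we encode equations in a configuration of curves and take an abelian cover. Two difficulties arise. Pencils in the configuration enlarge the fundamental group of the cover, and auxiliary branch curves bring their own moduli.

We solve the first by placing each curve in a $3\times3$ block with eight very positive curves (§2). These curves must be pinned down by rigid points. Constructing such points requires more curves, which need blocks of their own. We break this circle by counting. Only $O(N)$ curves are needed to rigidify an $N\times N$ grid with coordinates $t^{2^i}$ (§§3–4), and this grid is generic enough to pin down $O(N)$ new curves in general position (§5).

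## 2. A covering theorem

An *arrangement* on $Y$ is a finite set $\mathcal D=\{D_i\}$ of smooth irreducible curves, any two meeting transversally. A *crossing* is a point on at least two curves. It is a *node* if it lies on exactly two, and a *multiple point* otherwise.

A deformation of $(Y,\mathcal D)$ over a local Artin $\mathbb C$-algebra is a flat deformation of $Y$ and of each $D_i\subset Y$, such that the curves through each multiple point contain a common section through that point. Every crossing then extends to a unique section. Call the resulting functor $\operatorname{Def}(Y,\mathcal D)$.

Let $\sigma:W\to Y$ blow up the multiple points $P$. The divisor $D=\sum\tilde D_i+\sum E_P$ has simple normal crossings. A $(-1)$-curve extends uniquely to any deformation and can be contracted in the family. Hence (compare [V, Prop. 3.2])

$$\operatorname{Def}(Y,\mathcal D)\cong\operatorname{Def}(W,D')\quad\text{whenever}\quad \textstyle\sum\tilde D_i\le D'\le D.\tag{1}$$

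Fix a very ample $H$ over $\overline{\mathbb Q}$ with $K_Y+\frac23H$ ample. We also write $H$ for its pullbacks. Dualizing a presentation of $\Omega^1_Y$ gives an exact sequence with maps of constant rank,

$$0\to T_Y\to\mathcal O(k_1H)^{\oplus r_1}\to\mathcal O(k_2H)^{\oplus r_2},\qquad k_1,k_2>0.\tag{2}$$

Put $\kappa=3\max(k_1,k_2)$.

**Definition.** Let $c\geq1$, $d>12c$ and $d\equiv1\pmod 3$. A *block arrangement* is a nonempty arrangement partitioned into $3\times3$ arrays, called blocks. The $(1,1)$ entry of each block lies in $|H|$ and is called an *A-curve*. The other eight entries are algebraically equivalent to $dH$ and are called *B-curves*. We require:

- **(B1)** Each row and each column of each block has a *relation point*, lying on its three curves and on no others. Every other multiple point lies on at most one B-curve.
- **(B2)** Any two curves share at most $c$ multiple points.
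- **(B3)** For each B-curve $B$, the divisor $\tilde B-\kappa H$ is ample on the blow-up $Y_B$ of $Y$ at the multiple points lying on $B$.

**Proposition 1.** *For a block arrangement there is a smooth $(\mathbb Z/3)^r$-cover $f:X\to W$ with $K_X$ ample, $\pi_1(X)\xrightarrow{\sim}\pi_1(Y)$ and $\operatorname{Def}(X)\cong\operatorname{Def}(Y,\mathcal D)$.*

*Proof.* **Step 1: the cover.** Let $G$ be the $\mathbb F_3$-vector space with a generator $g_i$ for each $D_i$, subject to the relations that every row and column sums to zero. Each block contributes a summand $(\mathbb F_3^3/\langle(1,1,1)\rangle)^{\otimes2}$, whose entries are the tensors $e_a\otimes e_b$. Thus the $g_i$ are pairwise independent.

Since $d\equiv1\pmod3$, we have $\sum g_i\otimes[D_i]=(\sum g_i)\otimes[H]=0$ in $H^2(Y,G)$. The Gysin sequence gives a surjection $\pi_1(W\setminus D)\to G$ sending a meridian of $\tilde D_i$ to $g_i$. Let $f:X\to W$ be the associated normal cover.

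A meridian of $E_P$ is a product of meridians of the curves through $P$, so it maps to $g_P=\sum_{D_i\ni P}g_i$. This is zero at relation points. Any other multiple point lies on at least two A-curves and on at most two curves of each block. There $g_P$ has nonzero components in two blocks, so it is independent of each $g_i$.

The branch divisor $D^{\rm br}$ is therefore $D$ minus the exceptional curves over the relation points. At each of its nodes the two monodromies are independent, so $X$ is smooth.

**Step 2: ampleness.** We have $K_X\equiv f^*M$ with $M=K_W+\frac23D^{\rm br}$. At a relation point, $M\cdot E_P=1$. At any other point of multiplicity $m\geq3$, we have $M\cdot E_P=-1+\frac23(m-1)>0$.

For any $i$, the class $M$ is the sum of $\sigma^*(K_Y+\frac23D_i)$ and an effective $\mathbb Q$-divisor supported on the $E_P$ and the $\tilde D_j$ with $j\ne i$. So $M$ is big, and a suitable choice of $i$ shows that it is positive on any given nonexceptional curve. Hence $M$ is ample.

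**Step 3: the fundamental group.** We first show, by an argument of Nori [N], that the meridian of a B-curve $B$ is central in $\pi_1(W\setminus D)$. Take a tubular neighbourhood $U$ of $\tilde B$ which the other components of $D$ meet in fibres. The meridian is central in $\pi_1(U\setminus D)$.

By (B3), some multiple $n\tilde B$ is very ample on $Y_B$, and $U$ contains a general member $C$ of $|n\tilde B|$. The Lefschetz theorem for the smooth quasi-projective surface $W\setminus D\subset Y_B$ says that $\pi_1(C\setminus D)\to\pi_1(W\setminus D)$ is onto [FL, Thm. 1.1]. This proves centrality.

Let $\Pi$ be the quotient of $\pi_1(W\setminus D^{\rm br})$ by the cubes of all meridians. Then $\pi_1(X)=\ker(\Pi\to G)$. Let $\Pi_0$ be the kernel of $\Pi\to\pi_1(W)$, which is normally generated by meridians.

At a relation point $E_P$ has not been removed, so a product of meridians of the three curves is trivial in $\Pi$. The first row of each block then shows that the meridian of its A-curve is also central. Thus $\Pi_0$ is central and generated by the meridians of the $\tilde D_i$, and these satisfy all the defining relations of $G$.

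Consequently $\Pi_0\to G$ is an isomorphism. Hence $\Pi=\Pi_0\times\pi_1(X)$, and $\pi_1(X)\to\pi_1(W)=\pi_1(Y)$ is an isomorphism.

**Step 4: deformations.** For $\chi\in\operatorname{Hom}(G,\mathbb F_3)$, let $a_i,a_P\in\{0,1,2\}$ represent $\chi(g_i),\chi(g_P)$. Let $D^\chi$ be the sum of the components of $D^{\rm br}$ whose coefficient $a$ is not $2$. Pardini's formulas [Par, Thm. 2.1 and Prop. 4.1] give

$$f_*T_X=\bigoplus_\chi T_W(-\log D^\chi)\otimes L_\chi^{-1},\qquad 3L_\chi\sim\sum a_i\tilde D_i+\sum a_PE_P,$$

with invariant summand $T_W(-\log D^{\rm br})$. We will prove

$$H^1\big(T_W(-\log D^\chi)\otimes L_\chi^{-1}\big)=0\qquad(\chi\neq0).\tag{3}$$

Granting this, the natural map $\operatorname{Def}(W,D^{\rm br})\to\operatorname{Def}(X)$ is bijective on tangent spaces and injective on obstruction spaces. Both functors are prorepresentable because $H^0(T_X)=0$, so the map is an isomorphism. (This criterion is due to Fantechi–Pardini and Manetti; see [BBP, §2].) Then (1) finishes the proof.

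Fix $\chi\ne0$ and put $L=L_\chi$ and $\mathcal T=T_W(-\log D^\chi)$. Call $D_i$ *logarithmic* if $a_i\le1$. A block on which $\chi$ is nonzero has at least two nonzero rows, and each has integer sum at least $3$. In such a block,

$$\textstyle\sum_{\text{B-curves}}a_j\ge4.\tag{4}$$

*(a) We have $H^1(\sigma^*T_Y\otimes L^{-1})=0$.* Choose a B-curve $B$ with nonzero coefficient. For $k=k_1,k_2$,

$$L-kH\equiv\tfrac13(\tilde B-3kH)+\Delta,$$

where $\Delta$ is supported on $D$ and has coefficients in $[0,1)$. The first term is nef and big by (B3). Kawamata–Viehweg vanishing gives $H^j(W,kH-L)=0$ for $j=0,1$. Now use the pullback of (2).

*(b) If $D_i$ is logarithmic, then $L\cdot\tilde D_i>D_i^2$.* Let $s_{ij}\le c$ be the number of multiple points shared by $D_i$ and $D_j$. Then

$$3L\cdot\tilde D_i=a_iD_i^2+\sum_{j\ne i}a_j(D_i\cdot D_j-s_{ij})+\sum_{P\in D_i}(a_P-a_i).$$

We have $a_P-a_i\ge-1$, and $a_P=a_i$ if all other curves through $P$ have coefficient zero. So the last sum is at least $-\sum_{j\neq i}a_js_{ij}$, and

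$$3L\cdot\tilde D_i\ge\sum_ja_j(D_i\cdot D_j-2c).$$

Put $h=H\cdot D_i\ge1$. By (4), each block on which $\chi\neq0$ contributes at least $4(dh-2c)-4c>3dh\ge3D_i^2$. This proves (b).

*(c) Every section $s$ of $(\sigma^*T_Y/\mathcal T)\otimes L^{-1}$ is zero.* For logarithmic $D_i$, the image of $s$ in $N_{D_i/Y}\otimes L^{-1}|_{\tilde D_i}$ vanishes by (b).

Next, $\sigma^*T_Y/T_W=\bigoplus_P\mathcal O_{E_P}(1)$, and its fibre at $E_P\cap\tilde D_i$ is the normal line of $D_i$ at $P$. So the image $s_P$ of $s$ on $E_P$ is a section of a line bundle of degree

$$1-L\cdot E_P=1-\Big\lfloor\tfrac13\textstyle\sum_{D_i\ni P}a_i\Big\rfloor,$$

and it vanishes where $E_P$ meets a logarithmic curve. At least three curves pass through $P$. If the degree is $1$, at least two of them are logarithmic. If it is $0$, at least one is. In all cases $s_P=0$.

Thus $s$ is a section of $(T_W/\mathcal T)\otimes L^{-1}=\bigoplus_{C\subset D^\chi}\mathcal O_C(C-L)$. Every summand has negative degree, by (b) and because $L\cdot E_P\ge0$. Hence $s=0$.

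Statements (a) and (c) imply (3). ∎

## 3. Rigid line arrangements avoiding a given curve

For a finite set $\Sigma\subset\overline{\mathbb Q}\setminus\{-1\}$ containing $0$, let $\mathcal L(\Sigma)$ consist of the line at infinity, the lines $x=-1$ and $y=-1$, and the lines

$$x=a,\qquad y=a,\qquad x+y=a,\qquad 1+y=(1+a)(1+x)\qquad(a\in\Sigma).$$

We call $a$ the *label* of these four lines. The next lemma performs von Staudt's arithmetic with very small numbers, so that general position is preserved however long the computation is.

**Lemma 2.** *Let $S\subset\mathbb P^2(\overline{\mathbb Q})$ be finite and nonempty. Let $\Delta\subsetneq\mathbb P^2$ and $\Lambda\subsetneq(\mathbb P^2)^\vee$ be Zariski closed, and suppose $\Lambda$ contains no pencil centred at a point of $S$. There are affine coordinates over $\overline{\mathbb Q}$, a rational $t\in(0,1)$, and arrangements $\mathcal L_N=\mathcal L(\Sigma_N)$ for $N\ge1$, with $O(N)$ lines, such that:*

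1. *no line lies in $\Lambda$, every point of $S$ is a crossing, and no other crossing lies on $\Delta$;*
2. *with $t_i=t^{2^i}$, the* grid points *$(t_i,t_j)$, $0\le i,j\le N$, are crossings outside $S$;*
3. *every deformation of $(\mathbb P^2,\mathcal L_N)$ is trivial.*

*Proof.* **A limiting arrangement.** Choose general coordinates. Let $\Xi$ be the set of coordinates of the points of $S$, and put $\Sigma_*=\{0\}\cup\Xi\cup(-\Xi)$.

The four coordinates of any two points vary independently with the coordinate system. So the numbers $0,-1,\pm\xi$ ($\xi\in\Xi$) are distinct, the listed lines of $\mathcal L(\Sigma_*)$ are distinct, and a point $(\xi,\eta)\in S$ lies only on $x=\xi$ and $y=\eta$.

We claim that $\mathcal L(\Sigma_*)$ satisfies assertion 1. Each requirement is Zariski open in the coordinate system, so we can check them separately. Moving the coordinate system by the stabilizer of a point does not change that point's coordinates.

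- A line involves a label from at most one $P\in S$. The stabilizer of $P$ is transitive on the lines through $P$ and on the lines missing $P$. So the line can be moved out of $\Lambda$.
- A crossing outside $S$ involving labels from at most one point $P$ can be moved off $\Delta$ by the stabilizer of $P$.
- A crossing involving labels from two points $P,P'$ depends on only one coordinate of each. Varying the other two coordinates shows that it is in general not on the line $PP'$. The stabilizer of $P$ and $P'$ is transitive on the complement of that line.

This proves the claim.

**The labels.** Write $a\circ b=a+b+ab$. Let $t=1/n$, with $n$ a large integer. Let $\Sigma_N$ consist of $\Sigma_*$ and the following numbers:

- $jt^2$ for $1\le j\le n$;
- $t_i,\ 2t_i,\ t_i^2,\ t_i\circ t_i$ for $0\le i\le N$;
- for each $\alpha\in-\Xi$, with minimal polynomial $F=\sum_{j=0}^e n_jT^j\in\mathbb Z[T]$, the numbers $u_j=t\alpha^j$, $\alpha+u_j$ and $\alpha\circ u_j$ for $0\le j\le e$;
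- for each such $\alpha$, all partial sums on both sides of $\sum_{n_j>0}n_ju_j=\sum_{n_j<0}|n_j|u_j$, adding one $u_j$ at a time.

All new labels lie within $O(t)$ of $\{0\}\cup(-\Xi)$, uniformly in $N$. So each line of $\mathcal L_N$ is close to a line of $\mathcal L(\Sigma_*)$.

Two lines close to the same limiting line meet at the centre of their pencil, which is a crossing of $\mathcal L(\Sigma_*)$. Two lines close to different limiting lines meet near a crossing of $\mathcal L(\Sigma_*)$. If that crossing is in $S$, they meet exactly there, since no new label is near $\Xi$. Thus assertions 1 and 2 hold for one large $n$ and all $N$. With this $n$ fixed, $|\Sigma_N|=O(N)$.

**Rigidity.** It suffices to treat first order deformations. Normalize so that $(0,0)$, $(-1,-1)$ and the centres of the vertical and horizontal pencils are fixed. The incidences at $(a,a)$, $(a,0)$, $(0,a)$ and the four pencil centres show that the four lines with label $a$ deform to the four lines with a common label $a+\epsilon\,\partial(a)$, where $\partial(0)=0$.

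The incidence at $(a,b)$ gives $\partial(a+b)=\partial(a)+\partial(b)$ whenever $a,b,a+b\in\Sigma_N$. If also $ab,\,a\circ b\in\Sigma_N$, the incidence at $(b,a\circ b)$ then gives $\partial(ab)=a\partial(b)+b\partial(a)$.

Hence $\partial(t)=n\partial(t^2)=2\partial(t)$, so $\partial(t)=0$, and all $\partial(t_i)=0$. By induction, $\partial(u_j)=tj\alpha^{j-1}\partial(\alpha)$. The partial sums give $tF'(\alpha)\partial(\alpha)=0$, so $\partial(\alpha)=0$. It follows that $\partial$ vanishes on all of $\Sigma_N$. ∎

## 4. An arrangement on $Y$ with prescribed deformations

We use Mnëv–Sturmfels universality in the form proved by Lee and Vakil [LV, main theorem and §2.1]. An *incidence scheme* parametrizes distinct points $P_i$ and distinct lines in the plane, with all incidences and non-incidences prescribed. The points $P_1,\dots,P_4$ form a fixed frame, every crossing is some $P_i$, and every line contains at least three of the $P_i$. Their theorem says that every pointed scheme of finite type over $\mathbb Z$ locally receives a smooth pointed morphism from an incidence scheme.

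Taking a model of $Z$ and changing base gives an incidence scheme $I$ over $\overline{\mathbb Q}$ and a smooth morphism of germs $(I,o)\to(Z,z)$.

**Proposition 3.** *There are a finite morphism $\varphi:Y\to\mathbb P^2$ with $\varphi^*\mathcal O(1)=\mathcal O(H)$, affine coordinates, a rational $t\in(0,1)$, and arrangements $\mathcal A_N\subset|H|$ of $O(N)$ curves, all over $\overline{\mathbb Q}$, such that:*

1. *$\operatorname{Def}(Y,\mathcal A_N)$ is the formal germ of $Z_{\mathbb C}$ at $z$, and all these deformations are trivial on $Y$;*
2. *every point above a grid point $(t_i,t_j)$, $0\le i,j\le N$, is a crossing, and every curve of $\mathcal A_N$ through it is the preimage of a line under $\varphi$.*

*Proof.* All general choices are made over $\overline{\mathbb Q}$.

**Step 1: points that control $Y$.** Choose finite maps $\varphi,\varphi':Y\to\mathbb P^2$, given by nets in $|H|$, whose ramification curves have no common component. Then

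$$\mathcal N=\operatorname{coker}\big(T_Y\to\varphi^*T_{\mathbb P^2}\oplus\varphi'^*T_{\mathbb P^2}\big)$$

is torsion free. Its sections classify first order deformations of $(Y,\varphi,\varphi')$ with fixed targets [H]. Choose a nonempty finite set of general points $w_i$ such that no nonzero section of $\mathcal N$ vanishes at all of them. Induction on the length of the base gives:

$(*)$ A deformation of $(Y,\varphi,\varphi')$ is trivial if each $w_i$ extends to a section with constant images under both maps.

Apply Lemma 2 with $N=1$ and $S=\{\varphi'(w_i)\}$. Take $\Delta$ to be the branch curve of $\varphi'$, and $\Lambda$ the set of lines whose pullback is not smooth. Pulling back gives an arrangement $\mathcal A'$ on $Y$.

Call a line *admissible* if its pullback under $\varphi$ is smooth and transverse to every curve of $\mathcal A'$. This is an open condition. By Bertini's theorem it holds for a general line through any point off the branch curve of $\varphi$. Let $\Delta_0$ be the union of that branch curve and the $\varphi$-images of the curves of $\mathcal A'$.

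**Step 2: removing the smooth factor from $I$.** To the configuration $o$ add all lines $O_kP_i$, where $O_1,O_2$ are general points. Call the resulting arrangement $\mathcal M$. Its multiple points are among the $P_i$ and $O_k$. Its deformations fixing $P_1,\dots,P_4,O_1,O_2$ are therefore given by $(I,o)$.

The positions of the lines $O_kP_i$ in their pencils determine the configuration scheme-theoretically, so their differentials span the cotangent space of $I$ at $o$. Select some of these lines whose differentials restrict to a basis of the cotangent space of the fibre of $I\to Z$. Keeping the selected lines fixed defines a subscheme $I'\subset I$ which is étale over $Z$ at $o$.

Move $\mathcal M$ by a general projective transformation. Its lines are then admissible and miss the images of the crossings of $\mathcal A'$, and its crossings lie off $\Delta_0$. Let $S_0$ consist of $P_1,\dots,P_4,O_1,O_2$ and one general point on each selected line. Then $(I',o)$ parametrizes the deformations of $\mathcal M$ that preserve all incidences with the fixed points of $S_0$.

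**Step 3: the arrangement.** Put $S=S_0\cup\{\varphi(w_i)\}$. Let $J$ consist of the crossings of $\mathcal M$ outside $S_0$ and the points where lines of $\mathcal M$ meet $\Delta_0$. This is a finite set disjoint from $S$.

Apply Lemma 2 to $S$, with $\Delta=\Delta_0\cup\bigcup\mathcal M$. Let $\Lambda$ consist of the inadmissible lines, the lines of $\mathcal M$, and the lines meeting $J$. Define

$$\mathcal A_N=\mathcal A'\cup\varphi^{-1}(\mathcal M\cup\mathcal L_N).$$

All crossings of $\mathcal M\cup\mathcal L_N$ are off the branch curve, so this is an arrangement. Assertion 2 holds because the grid points lie off $\Delta$.

By construction, a multiple point of $\mathcal A_N$ on a curve of $\varphi^{-1}(\mathcal M)$ lies either above $S_0$, or above a multiple point of $\mathcal M$ and only on curves of $\varphi^{-1}(\mathcal M)$. Moving $\mathcal M$ and keeping everything else fixed therefore defines a map

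$$(I',o)\to\operatorname{Def}(Y,\mathcal A_N).\tag{5}$$

**Step 4: the map (5) is an isomorphism.** Consider a deformation over an Artin ring $R$, with total space $\mathcal Y$. Let $\mathcal C_1,\mathcal C_2,\mathcal C_3$ be the deformations of the preimages $C_1,C_2,C_3$ of three concurrent lines, in either plane. We claim that they lie in a pencil.

Their pairwise intersections are all the same union of sections. So $\mathcal O(\mathcal C_1-\mathcal C_2)$ is trivial on $\mathcal C_3$, as well as on $Y$. Since $H^1(Y,-H)=0$, the map $H^1(\mathcal O_Y)\to H^1(\mathcal O_{C_3})$ is injective. Induction on the length of $R$ gives $\mathcal C_1\sim\mathcal C_2$, and likewise $\mathcal C_1\sim\mathcal C_3$.

We also have $H^1(\mathcal Y,\mathcal O(-\mathcal C_1))=0$. The Koszul sequence of $\mathcal C_1\cap\mathcal C_2$ now shows that the equation of $\mathcal C_3$ is an $R$-linear combination of the other two equations. This proves the claim.

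Apply the claim to the line at infinity together with $x=0$ and $x=-1$, and then together with $y=0$ and $y=-1$. The three coordinate curves remain linearly equivalent, so their equations define a deformation $\varphi_R:\mathcal Y\to\mathbb P^2_R$ of $\varphi$.

By the claim, if two lines through a point give deformed curves that are pullbacks of lines under $\varphi_R$, then so does every line of the arrangement through that point, and the deformed lines remain concurrent. This applies successively to:

- the vertical and horizontal lines of $\mathcal L_N$;
- its other lines, which pass through $(a,0)$ or $(-1,-1)$;
- the lines $O_kP_i$, since $O_k$ is a crossing of $\mathcal L_N$;
- the remaining lines of $\mathcal M$, each of which contains some $P_i$.

We obtain a deformation of $\mathcal M\cup\mathcal L_N$. By Lemma 2 we may compose $\varphi_R$ with a projectivity so that $\mathcal L_N$, and hence $S$, is constant. In the same way we obtain $\varphi'_R$ with constant line arrangement.

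Each $w_i$ is a multiple point, and its section has constant images under both maps. By $(*)$, the triple $(\mathcal Y,\varphi_R,\varphi'_R)$ is constant. Only $\mathcal M$ moves, and it gives an $R$-point of $I'$. So (5) is surjective.

An isomorphism between two such deformations preserves the constant curves $\varphi^{-1}(\mathcal L_N)$, so it commutes with $\varphi$. The two deformations of $\mathcal M$ then coincide. So (5) is injective. ∎

## 5. Completing the arrangement to blocks

### A counting lemma

Call a constructible subset of $\mathbb C^m$ *thin* if it is not Zariski dense. Call it *very thin* if it is not dense in any affine subspace obtained by fixing at most two coordinates.

For a positive integer $K$, let $\Omega_N$ be the set of $m$-tuples of distinct elements of $\{t_j: 0\le j\le N,\ K\mid j\}$. Thus $|\Omega_N|\sim(N/K)^m$. The following lemma is a uniform version of Kronecker substitution.

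**Lemma 4.** *Let $(V_\theta)$ be a constructible family of subsets of $\mathbb C^m$, $m\geq3$, parametrized by a scheme of finite type. For every sufficiently large $K$ there is a constant $C$, independent of $\theta$ and $N$, such that*

$$|V_\theta\cap\Omega_N|\le\begin{cases}CN^{m-1}&\text{if }V_\theta\text{ is thin},\\ CN^{m-3}&\text{if }V_\theta\text{ is very thin}.\end{cases}$$

*Proof.* There is a bound $b$ such that every thin $V_\theta$ lies in the zero set of a nonzero polynomial $\Phi=\sum c_\alpha x^\alpha$ of degree at most $b$. Let $M$ be the number of monomials of degree at most $b$, and take $2^{K-1}>b$.

Suppose $\Phi$ vanishes at $(t_{j_1},\dots,t_{j_m})\in\Omega_N$. Comparing its two largest terms gives $\alpha\ne\beta$ with

$$1\le|c_\alpha/c_\beta|\,t^{w}\le M,\qquad w=\sum_i(\alpha_i-\beta_i)2^{j_i}.$$

For each pair $\alpha,\beta$, at most $1+\log M/|\log t|$ integers $w$ satisfy this inequality. Expansions in base $2^K$ with digits of absolute value less than $2^{K-1}$ are unique. So $w$ determines the nonempty set $\{j_i:\alpha_i\ne\beta_i\}$.

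Hence $V_\theta\cap\Omega_N$ is covered by a bounded number of hyperplanes $x_i=\text{const}$, and the bound does not depend on the coefficients of $\Phi$. This gives the first estimate.

The slices of the $V_\theta$ obtained by fixing one or two coordinates also form constructible families. Choose $K$ large for these as well. If $V_\theta$ is very thin, we can apply the covering statement three times in succession, which gives the second estimate. ∎

### Adding one curve

Put $c=H^2+3$. Let $\mathcal H$ be the scheme of effective divisors algebraically equivalent to $dH$. For large $d$ it is a projective bundle over a translate of $\operatorname{Pic}^0Y$, of dimension

$$u=\chi(\mathcal O_Y(dH))-1+q(Y)=\tfrac12d^2H^2+O(d).$$

Fix a large $d\equiv1\pmod3$ with $d>\max(12c,\kappa+3)$ and $6\le u\le(d-\kappa-3)^2H^2$, such that $B-4H$ is very ample for all $B\in\mathcal H$. This choice does not depend on $N$. We need two facts.

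**(F1)** *For any set $J$ of at most four points, the family $\mathcal H_J$ of divisors containing $J$ is irreducible of dimension $u-|J|$. Its general member is smooth, is transverse to any given smooth curve, and misses any given point outside $J$.*

Indeed, $J$ imposes independent conditions on each $|B|$. Since $\mathcal I_J(4H)$ is globally generated, $|B-J|$ is very ample on the blow-up of $J$. Apply Bertini's theorem there.

**(F2)** *On the blow-up of $v\le u$ general points, $(d-\kappa-2)H-\sum E_i$ is ample.*

Ampleness is open, so we may put the points on a smooth curve $C\in|(d-\kappa-3)H|$. Then $\tilde C^2\ge0$, so $\tilde C$ is nef, and $\tilde C+H$ is ample by Nakai's criterion.

**Lemma 5.** *The following holds for all large $N$. Let $\mathcal D$ be an arrangement obtained from $\mathcal A_N$ by adding at most $8|\mathcal A_N|$ members of $\mathcal H$, each containing at most $u$ crossings of $\mathcal A_N$. Let $Q$ be a set of at most two crossings of $\mathcal D$, and put $v=u-|Q|$. Then there are $B\in\mathcal H$ and distinct points $y_1,\dots,y_v\notin Q$ such that:*

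1. *$B$ is smooth and transverse to each curve of $\mathcal D$, and the crossings of $\mathcal D$ on $B$ are exactly $Q\cup\{y_i\}$;*
2. *the $\varphi(y_i)$ are grid points, no three collinear, and no $y_i$ lies on a curve of $\mathcal D\setminus\mathcal A_N$;*
3. *$H^0\big(B,N_{B/Y}(-Q-\sum y_i)\big)=0$;*
4. *the conclusion of (F2) holds for the $y_i$.*

*Proof.* Let $\mathcal U$ be the variety of tuples $(B,y_1,\dots,y_v)$ with $B\in\mathcal H_Q$ and distinct $y_i\in B\setminus Q$. It has dimension $2v$. Let $\rho:\mathcal U\to(\mathbb P^2)^v$ send a tuple to $(\varphi(y_i))_i$. We look for a point of $\Omega_N\subset\mathbb C^{2v}$ that has a preimage under $\rho$ and has no bad preimage.

**Thin conditions.** For smooth $B\in\mathcal H_Q$, the space $H^0(N_{B/Y}(-Q))$ is the tangent space of the projective bundle $\mathcal H_Q$, so it has dimension $v$. Thus assertion 3 holds for general $y_i\in B$. The locus in $\mathcal U$ where $B$ is singular or assertion 3 fails therefore has dimension less than $2v$, and its image is thin.

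Off this locus $\rho$ is quasi-finite, by assertion 3. So the complement of $\rho(\mathcal U)$ is thin too. Collinearity of three points and failure of assertion 4 also give thin sets.

**Very thin conditions.** For each crossing $x\notin Q$ of $\mathcal D$, consider the locus in $\mathcal U$ where $x\in B\setminus\{y_1,\dots,y_v\}$. For each $C\in\mathcal D$, consider the locus where $B$ is not transverse to $C$. There are $O(N^2)$ such loci. We claim that each has very thin image.

Fix $\varphi(y_a)$ and $\varphi(y_b)$ for some $a\neq b$. This leaves finitely many choices of $y_a,y_b$. By (F1) with $J=Q\cup\{y_a,y_b\}$, the bad curves $B$ form a family of dimension at most $v-3$. The other points contribute $v-2$ dimensions. The total is less than $2(v-2)=\dim(\mathbb P^2)^{v-2}$. Any two coordinates of $\mathbb C^{2v}$ belong to some such pair of points, so the claim follows.

**Counting.** All these sets belong to finitely many constructible families, with parameters $Q$, $x$ and $C\in|H|\sqcup\mathcal H$. These families do not depend on $N$. Choose $K$ for them by Lemma 4. Together they exclude

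$$O(N^{2v-1})+O(N^2)\cdot O(N^{2v-3})=O(N^{2v-1})$$

points of $\Omega_N$.

Finally, only $O(N)$ grid points have a preimage on a curve of $\mathcal D\setminus\mathcal A_N$. Avoiding them excludes another $O(N^{2v-1})$ tuples. Since $|\Omega_N|\sim(N/K)^{2v}$, some tuple remains. ∎

### Proof of the Main Theorem

Take $N$ large. Make each curve of $\mathcal A_N$ the $(1,1)$ entry of its own block. Fill the other entries one at a time, in lexicographic order, using Lemma 5. If the new entry completes a row or a column, put into $Q$ a node where the other two curves of that row or column meet. Thus $|Q|\le2$. Call the points $y_i$ the *anchors* of the new curve.

By assertions 1 and 2 of Lemma 5, the following statements hold at every stage:

- The multiple points on a B-curve are its anchors and the relation points already created in its row and column.
- Its anchors are the only crossings of $\mathcal A_N$ on it, and they lie on no other B-curve.
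- Each relation point lies on exactly three curves.

An A-curve contains at most two anchors of a given B-curve, by assertion 2 of Proposition 3 and non-collinearity. So two curves share at most $\max(H^2,3)\le c$ multiple points. A B-curve meets every other curve in at least $d>c$ points. Hence the required nodes exist, and the process can be completed. The final arrangement $\mathcal D$ satisfies (B1) and (B2).

If $B$ has anchors $y_i$ and relation points $P,P'$, then on $Y_B$

$$\tilde B-\kappa H\equiv\Big((d-\kappa-2)H-\sum E_{y_i}\Big)+(H-E_P)+(H-E_{P'}).$$

All three terms are nef. The first is big and is positive on every curve except $E_P$ and $E_{P'}$, on which the sum has degree $1$. This proves (B3).

Next, adding a curve $B$ does not change the deformation functor. Inductively, every deformation of the previous arrangement is trivial on $Y$. It determines sections through the $u$ crossings $Q\cup\{y_i\}$. Extending the deformation means deforming $B$ so that it contains these sections.

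The space of members of $\mathcal H$ with $u$ marked points is smooth of dimension $2u$ at $(B,Q,(y_i))$. By assertion 3 of Lemma 5, its map to $Y^u$ has injective differential there, so it is étale. The extension therefore exists and is unique.

Hence $\operatorname{Def}(Y,\mathcal D)\cong\operatorname{Def}(Y,\mathcal A_N)$. Propositions 1 and 3 now give $X$ with the three required properties, since formally isomorphic analytic germs are isomorphic [A1].

Each $B$ is isolated among the divisors through its $u$ prescribed $\overline{\mathbb Q}$-points, so it is defined over $\overline{\mathbb Q}$. Hence so are $W$ and its cover $X$. Finally, $K_X^2=|G|\,(K_W+\frac23D^{\rm br})^2\ge|G|/9$, which tends to infinity with $N$. ∎

## 6. Proofs of the corollaries

We use that surfaces with ample canonical bundle form a Deligne–Mumford stack locally of finite type over $\mathbb Q$. Kuranishi spaces are the germs of its étale charts.

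**Corollary A.** By the Lefschetz theorem, a projective group is the fundamental group of a surface. Spreading out and specializing gives a diffeomorphic surface $Y$ over $\overline{\mathbb Q}$. Apply the Main Theorem with $Z$ a reduced point. ∎

**Corollary B.** One direction is the Main Theorem with $Z$ a reduced point. Conversely, a rigid $X$ with $K_X$ ample is an isolated point of the moduli space, so it is defined over $\overline{\mathbb Q}$. Its automorphism group is finite, so all its automorphisms, and hence $X/G$, are defined over $\overline{\mathbb Q}$. ∎

**Corollary C.** Necessity follows from the description of the moduli stack. Conversely, let $z\in Z(\mathbb C)$, and choose a $\overline{\mathbb Q}$-point $z_0$ in the $\overline{\mathbb Q}$-Zariski closure of $z$. The Main Theorem gives $X_0$ over $\overline{\mathbb Q}$ with fundamental group $\Gamma$ and Kuranishi space $(Z,z_0)$.

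By Artin approximation [A2], $(Z,z_0)$ and a chart of the stack at $X_0$ have a common pointed étale neighbourhood $Z'$. After spreading out and specializing, we may take $Z'$ connected and defined over $\overline{\mathbb Q}$. Its image in $Z$ is open and contains $z_0$, so it contains $z$. A complex point of $Z'$ above $z$ gives a surface with Kuranishi space $(Z,z)$. This surface is deformation equivalent to $X_0$, so its fundamental group is $\Gamma$. ∎

**Corollary D.** Choose a binary quartic $F$ over $\overline{\mathbb Q}$, with distinct roots, whose $j$-invariant is not fixed by $\tau$. The algebra

$$R=\overline{\mathbb Q}[x,y]/\big((F)+(x,y)^5\big)$$

determines this invariant through its associated graded ring, even after extending scalars to $\mathbb C$. Apply the Main Theorem with $Y=\mathbb P^2$ and $Z=\operatorname{Spec}R$. Then $X$ and $X^\tau$ have nonisomorphic zero-dimensional Kuranishi spaces. They are distinct isolated points of the moduli space, so they are not deformation equivalent.

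The surface $X^\tau$ is the cover attached to the conjugate block arrangement, so it is also simply connected. Conjugation preserves the Chern numbers and the divisibility of the canonical class by $2$. The two intersection forms thus have the same rank, signature and parity, and the surfaces are homeomorphic by Freedman's theorem. ∎

## References

- [A1] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).
- [A2] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).
- [BBP] C. Böhning, H.-C. Graf von Bothmer, R. Pignatelli, *A rigid, not infinitesimally rigid surface with K ample*, Boll. Unione Mat. Ital. 15 (2022).
- [BC] I. Bauer, F. Catanese, *On rigid compact complex surfaces and manifolds*, arXiv:1609.08128.
- [BCG] I. Bauer, F. Catanese, F. Grunewald, *Faithful actions of the absolute Galois group on connected components of moduli spaces*, arXiv:1303.2248.
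- [BP] I. Bauer, R. Pignatelli, *Rigid but not infinitesimally rigid compact complex manifolds*, arXiv:1805.02559.
- [EV] R. Easton, R. Vakil, *Absolute Galois acts faithfully on the components of the moduli space of surfaces*, arXiv:0704.3231.
- [FG] D. Frapporti, C. Gleissner, *Rigid manifolds of general type with non-contractible universal cover*, Geom. Dedicata 217 (2023).
- [FL] W. Fulton, R. Lazarsfeld, *Connectivity and its applications in algebraic geometry*, Lecture Notes in Math. 862 (1981).
- [H] E. Horikawa, *On deformations of holomorphic maps I*, J. Math. Soc. Japan 25 (1973).
- [LV] S. H. Lee, R. Vakil, *Mnëv–Sturmfels universality for schemes*, arXiv:1202.3934.
- [N] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).
- [Pa] K. Paranjape, *A geometric characterization of arithmetic varieties*, arXiv:math/0111091.
- [Par] R. Pardini, *Abelian covers of algebraic varieties*, J. reine angew. Math. 417 (1991).
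- [SU] M. Stover, G. Urzúa, *Rigid surfaces arbitrarily close to the Bogomolov–Miyaoka–Yau line*, arXiv:1909.00435.
- [V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).
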